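\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Oscillations past a single plane body]{Self--sustained oscillations of a viscous flow past a single plane body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that one rigid body at rest in a steady plane viscous stream can make the stream oscillate. The body is a smooth convex plate in an infinite straight channel. There is no external force, the no--slip condition holds on the whole boundary, and the velocity tends to Poiseuille flow at both ends. We show that the Navier--Stokes equations undergo a Hopf bifurcation to time--periodic solutions. Earlier bifurcation theorems for flow past a body assume that an eigenvalue crosses the imaginary axis. Here the crossing is proved. It is produced by a feedback loop around the plate, and the only outside spectral input is the rigorous description of the critical point of Poiseuille flow by Walters and Bassom.
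\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a steady stream meets a body at a high enough Reynolds number, the flow starts to oscillate although nothing in the data depends on time. The K\'arm\'an vortex street is the best known outcome. It raises two mathematical questions: whether the equations of motion support the observed pattern, and whether they produce the oscillation in the first place.

Much is known about the first question. The point vortex street of von K\'arm\'an \cite{Karman} was given finite cores numerically by Saffman and Schatzman \cite{SS}, and Garc\'ia \cite{Garcia} proved that such streets of patches exist for the Euler equations and related models. Further constructions are due to Cao, Qin, Zhan and Zou \cite{CQZZ}, Oikonomou and Walsh \cite{OW}, and Jeong, Qin and Woo \cite{JQW}. These works remove both the body and the viscosity. As explained in \cite{Garcia}, they model the street once it has been generated, because the exact problem is hard to approach.

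The second question concerns that exact problem, and the expected answer is a Hopf bifurcation. The general theory goes back to Iudovich \cite{Iudovich}, Iooss \cite{Iooss}, and Joseph and Sattinger \cite{JS}. It was extended to flow past a body by Sazonov \cite{Sazonov}, among others, and in two dimensions by Galdi \cite{Galdi}. All these theorems suppose that the linearization at the steady flow has a simple, nonresonant, imaginary eigenvalue which crosses the axis. Such hypotheses have been verified in settings without a body. Arioli and Koch \cite{AK} gave a computer--assisted proof for a forced flow in a square with Navier boundary conditions. Li, Wang and Zhang \cite{LWZ}, building on Grenier, Guo and Nguyen \cite{GGN}, obtained space--periodic travelling waves near Poiseuille flow. We know of no verification in the literature for the unforced flow past a fixed body.

Our purpose is to give one, for a single convex body in two dimensions. Let $S=\R\times(0,2)$ and $U(y)=y(2-y)$. Given a compact set $K\subset S$, put $\Omega=S\setminus K$ and consider
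\begin{equation}\label{NS}
\left\{\begin{array}{ll}
\partial_t u+(u\cdot\nabla)u-\nu\Delta u+\nabla \mathrm{p}=0,\quad \operatorname{div}u=0,&\text{in }\R\times\Omega,\\
u=0,&\text{on }\R\times\partial\Omega,\\
u\to (U(y),0),&\text{as }|x|\to\infty.
\end{array}\right.
\end{equation}
The Reynolds number is $1/\nu$. To define the body, fix any closed convex set $P$ with smooth boundary such that
$$
[1,\infty)\times[\tfrac12,1]\subset P\subset[0,\infty)\times[\tfrac12,1],
$$
and set
\begin{equation}\label{plate}
K=\{(x,y):\ (x,y)\in\theta P\ \text{ and }\ (L-x,y)\in\theta P\}.
\end{equation}
This is a plate with rounded ends, of thickness $\theta/2$ and length about $L$. A gap of width $\theta/2$ separates it from the lower wall.

The mechanism is the following. Above the critical Reynolds number, Poiseuille flow amplifies Tollmien--Schlichting waves in a band of frequencies. Over the plate the channel is narrower and the band is shifted. Hence some frequencies are amplified along the plate and damped in the free channel. When such a wave reaches one end of the plate, its pressure drives a flux through the gap. By incompressibility this flux appears at once at the other end, where it launches a new wave. We reduce the eigenvalue problem to a scalar equation
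\begin{equation}\label{loop}
L\,\mathcal I-c\,e^{\mu L}+O(1)=0,
\end{equation}
where $\mathcal I$ is the impedance of the loop per unit length and $\mu$ is the spatial exponent of the wave over the plate. The main point is to show that the coupling constant $c$ is not zero. For large $L$, equation \eqref{loop} then has nondegenerate solutions with real frequency, and we arrive at our main result.

\begin{theo}\label{main}
There are numbers $R_*=5772.2218\ldots$ and $R^*>R_*$ with the following property. Let $I\subset(R_*,R^*)$ be a nonempty open interval, let $\theta>0$ be small enough and let $L\geq L_0(\theta,I)$. Then a steady flow past the plate \eqref{plate} undergoes a Hopf bifurcation at a Reynolds number in $I$. More precisely, there is a continuous family $(\nu_\varepsilon,\omega_\varepsilon,u_\varepsilon)$, $|\varepsilon|<\varepsilon_0$, with $1/\nu_\varepsilon\in I$ and $\omega_\varepsilon>0$, such that:
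\begin{enumerate}
\item $u_\varepsilon$ is a smooth solution of \eqref{NS} with viscosity $\nu_\varepsilon$, and $u_\varepsilon-(U,0)\in L^\infty(\R;H^1(\Omega))$;
\item $u_0$ is steady;
\item for $\varepsilon\neq0$, $u_\varepsilon$ is not steady, and is periodic in time with minimal period $2\pi/\omega_\varepsilon$.
\end{enumerate}
\end{theo}

Taking several disjoint intervals, we see that one plate can have as many Hopf points as we wish. The theorem does not treat a circular cylinder in an unbounded stream, and it makes no claim on the stability of the periodic solutions. Its proof uses the computer--assisted result of Walters and Bassom \cite{WB} on the Orr--Sommerfeld equation, quoted as Theorem \ref{WB}. All the rest is analytic. In particular, Theorem \ref{one} applies at any Reynolds number at which some explicit conditions on that ordinary differential equation hold.

The idea that feedback turns an amplifier into an oscillator is classical in fluid mechanics, see Rockwell and Naudascher \cite{RN}. The closest precedent we know is the formal analysis by Timoshin \cite{Timoshin} of Tollmien--Schlichting waves between two distant roughness elements. Eigenvalue conditions of exponential type in long domains go back to Kulikovskii \cite{Kul}, see also Sandstede and Scheel \cite{SaSc}.

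Section \ref{SecOS} collects what we need about the free channel. In Section \ref{SecPlate} we construct the steady flow and study how a disturbance passes from one end of the plate to the other. Section \ref{SecHopf} contains the bifurcation argument. Appendix \ref{App} describes the Stokes flow near an end of the plate.

We close with some notation. Velocities are written as $\nabla^\perp\psi=(\partial_y\psi,-\partial_x\psi)$. Functions are complex valued, the brackets $\langle\cdot,\cdot\rangle$ are bilinear, and a superscript $t$ denotes the transpose. We put $H=H^2_0(S)$, with norm $\|\cdot\|$, and $\|\psi\|_{ul}=\sup_j\|\psi\|_{H^2(S_j)}$, where $S_j=(j,j+1)\times(0,2)$. If $\mathcal V\subset H$ is a subspace, then $\mathcal V^\gamma=e^{\gamma x}\mathcal V$, with norm $\|\psi\|_\gamma=\|e^{-\gamma x}\psi\|$.

\section{The Orr--Sommerfeld problem}\label{SecOS}

Let $p=(\lambda,\nu)\in\C^2$ with $\Re\nu>0$. For perturbations $e^{\lambda t}\psi(x,y)$ of the stream function, the linearization at Poiseuille flow is
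$$
T_S=\nu\Delta^2-(\lambda+U\partial_x)\Delta+U''\partial_x .
$$
We have $T_S(e^{\mu x}\phi(y))=e^{\mu x}\cL_\mu\phi$, where $\cL_\mu:H^2_0(0,2)\to H^{-2}(0,2)$ is given by
\begin{equation}\label{OS}
\cL_\mu=\nu(\partial_y^2+\mu^2)^2-(\lambda+\mu U)(\partial_y^2+\mu^2)+\mu U''.
\end{equation}
If $\cL_\mu$ is not invertible, we call $\mu$ a \emph{root} of $p$, and we denote by $\phi$ and $\phi^*$ nonzero elements of $\ker\cL_\mu$ and $\ker\cL_\mu^t$. The root is \emph{simple} if these kernels have dimension one and
$$
d:=\langle\partial_\mu\cL_\mu\phi,\phi^*\rangle\neq0 .
$$

We recall some standard facts on elliptic problems in a strip, see \cite[Chapter 3]{NP}. Each vertical strip contains finitely many roots, and they vary continuously with $p$. If no root has real part $\gamma$, then $T_S:H^\gamma\to e^{\gamma x}H^{-2}(S)$ is invertible, with inverse
\begin{equation}\label{Fourier}
g\mapsto\frac1{2\pi i}\int_{\Re\mu=\gamma}e^{\mu x}\cL_\mu^{-1}\widehat g(\mu)\,d\mu,\qquad \widehat g(\mu)=\int_\R e^{-\mu x}g\,dx,
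\end{equation}
and this inverse maps $e^{\gamma x}H^{-1}$ into $e^{\gamma x}H^3$. The residue of the integrand at a simple root is $d^{-1}\langle g,e^{-\mu x}\phi^*\rangle e^{\mu x}\phi$.

A point $p=(-i\omega,\nu)$ with $\omega,\nu>0$ will be called \emph{real}, and identified with $(\omega,\nu)\in\R^2$.

\begin{defi}
A real point $(-i\omega,\nu)$ is admissible if $(-in\omega,\nu)$ has no imaginary root for $n=0$ and for every integer $n\geq2$.
\end{defi}

\subsection{Neutral waves near the critical Reynolds number}
We say that $\lambda$ is an eigenvalue at $(\alpha,\nu)$ if $i\alpha$ is a root of $(\lambda,\nu)$. The next statement is contained in \cite[Theorem 1 and Sections 3--4]{WB}. The eigenvalue used there is $-\lambda/\nu$, and $B$ is the closure of the set called the notch.

\begin{theo}[Walters--Bassom]\label{WB}
There are a rectangle $B=[\alpha_1,\alpha_2]\times[\nu_1,\nu_2]$, on which $\alpha=1.0205\ldots$ and $1/\nu=5772.2218\ldots$, and a function $\Lambda$ holomorphic near $B$, such that:
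\begin{enumerate}
\item On $B$, $\Lambda(\alpha,\nu)$ is an algebraically simple eigenvalue, $\Im\Lambda<0$, and all other eigenvalues have negative real part.
\item If $\alpha>0$, $\nu\geq\nu_1$ and some eigenvalue has nonnegative real part, then $\alpha_1<\alpha<\alpha_2$ and $\nu<\nu_2$.
\item $\Re\Lambda(\alpha,\nu_1)>0$ for some $\alpha\in(\alpha_1,\alpha_2)$.
\item $\partial_\alpha^2\Re\Lambda<0$ on $B$.
\end{enumerate}
\end{theo}

\begin{pro}\label{neutral}
There are $\nu_*\in(\nu_1,\nu_2)$ and positive analytic functions $\alpha(s)$, $\omega(s)$, $|s|\leq s_0$, such that, with $\nu(s)=\nu_*-s^2$, we have $\Lambda(\alpha(s),\nu(s))=-i\omega(s)$ and the following holds.
\begin{enumerate}
\item The only pairs $(\alpha,\omega)\in\R\times[0,\infty)$ for which $i\alpha$ is a root of $(-i\omega,\nu(s))$ are $(\alpha(\pm s),\omega(\pm s))$. The points $(-i\omega(s),\nu(s))$ are admissible.
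\item For $s\neq0$ the root $i\alpha(s)$ is simple. Its continuation $(\omega,\nu)\mapsto\mu$ is a local diffeomorphism from $\R^2$ to $\C$, and $s\,\partial_\omega\Re\mu<0$. Moreover, $\frac{d}{ds}(\alpha(s)-\alpha(-s))\neq0$.
\item Either $\omega(s)\neq\omega(-s)$ for all $s\neq0$, or $\omega$ is even.
\end{enumerate}
\end{pro}

\begin{proof}
Let $m(\nu)=\max_{[\alpha_1,\alpha_2]}\Re\Lambda(\cdot,\nu)$, so that $m(\nu_1)>0>m(\nu_2)$. Put $\nu_*=\sup\{\nu:m(\nu)>0\}$. At $\nu_*$ the maximum is zero, so it is attained at an interior point, and it is nondegenerate. Hence $m$ is analytic near $\nu_*$, and locally $\Re\Lambda=m(\nu)-v(\alpha,\nu)^2$ with $v$ analytic and $\partial_\alpha v>0$. By the choice of $\nu_*$, the function $m$ changes sign there. Thus $m(\nu(s))=s^{2l}\tilde m(s^2)$ with $l$ odd and $\tilde m>0$. We define $\alpha(s)$ by $v=s^l\tilde m^{1/2}$, and $\omega(s)=i\Lambda(\alpha(s),\nu(s))$.

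An integration by parts shows that $\mu=0$ is not a root when $\Re\lambda=0$ and $\nu>0$. Negative values of $\alpha$ reduce to positive ones by conjugation. Then (1) follows from Theorem \ref{WB}, once $s_0$ is so small that $\max\omega<2\min\omega$.

For $s\neq0$, $\partial_\alpha\Re\Lambda=-2v\,\partial_\alpha v$ has the sign of $-s$. In particular $\partial_\alpha\Lambda\neq0$, so the root is simple. From $\Lambda(-i\mu,\nu)=-i\omega$ we get
$$
\partial_\omega\mu=\frac1{\partial_\alpha\Lambda},\qquad \partial_\nu\mu=-\frac{i\,\partial_\nu\Lambda}{\partial_\alpha\Lambda}.
$$
This gives the sign of $\partial_\omega\Re\mu$, and the Jacobian equals $-\partial_\nu\Re\Lambda/|\partial_\alpha\Lambda|^2$. Differentiating $\Re\Lambda(\alpha(s),\nu(s))=0$, we see that it vanishes only if $\alpha'(s)=0$. The analytic functions $\alpha(s)$ and $\alpha(s)-\alpha(-s)$ are not constant. So (2) and (3) hold after reducing $s_0$.
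\end{proof}

The number in Theorem \ref{main} is $R_*=1/\nu_*$. The second alternative in (3) would force the group velocity of the critical wave to vanish, whereas its numerical value is about $0.38$, see \cite{StSt}. Since this value is not part of Theorem \ref{WB}, we shall treat both alternatives.

\subsection{Values at the wall}
The constant $c$ in \eqref{loop} will be expressed through the wall shear and the wall pressure of a neutral wave and of its adjoint. We control them by the enstrophy balance, whose use in this context goes back to Synge \cite{Synge}.

\begin{lem}\label{wall}
Let $\mu=i\alpha$ be an imaginary root of a real point, with $\dim\ker\cL_\mu=1$. Then $\phi^{*\prime\prime\prime}(0)\neq0$, and $\phi'''(0)\neq\beta\mu\phi''(0)$ for every $\beta\in\R$.
\end{lem}

\begin{proof}
Let $\psi\neq0$ solve the differential equation $\cL_\mu\psi=0$, with no boundary conditions, and be even or odd about $y=1$. Then $w=\psi''-\alpha^2\psi$ satisfies
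$$
\nu(w''-\alpha^2w)-i(\alpha U-\omega)w-2i\alpha\psi=0 .
$$
Since $\alpha\neq0$, we have $w\not\equiv0$. Multiplying by $\overline w$, integrating and taking real parts, we obtain
\begin{equation}\label{enstrophy}
-2\nu\Re(w'\overline w)(0)-4\alpha\Im(\psi\overline{\psi'})(0)=\nu\int_0^2\left(|w'|^2+\alpha^2|w|^2\right)dy>0 .
\end{equation}
Both $\phi$ and $\phi^*$ have a definite parity, because the kernels have dimension one. For $\psi=\phi$ we find $\Re(\phi'''\overline{\phi''})(0)<0$. As $\beta\mu$ is imaginary, the second claim follows.

The solutions with the parity of $\phi^*$ form a space of dimension two, so one of them, $\psi\neq0$, has $w(0)=0$. By \eqref{enstrophy}, $\psi'(0)\neq0$. Green's formula gives
$$
0=\int_0^2(\cL_\mu\psi)\phi^*dy=2\nu\left(\psi\phi^{*\prime\prime\prime}-\psi'\phi^{*\prime\prime}\right)(0).
$$
If $\phi^{*\prime\prime\prime}(0)=0$, then all the Cauchy data of $\phi^*$ vanish at $0$, which is impossible.
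\end{proof}

\section{The flow past a thin plate}\label{SecPlate}

The reflection $x\mapsto L-x$ preserves $\Omega$. It changes the signs of $U$ and of the roots, and leaves $\phi$ and $\phi^*$ unchanged. In order to use it later, we allow $U=\pm y(2-y)$ from now on. Let $\Psi_0(y)=\int_0^yU$ and $Q=\Psi_0(2)$. We always take $L\geq10$ and $\theta<1/4$. In Section \ref{SecPlate} all constants are independent of $\theta$ and $L$.

\subsection{Functional setting}
Stream functions are extended by a constant inside the plate. We use the closed subspaces $V_\infty\subset V_0\subset V$ of $H$ given by
$$
V=\{\psi\text{ is constant on }K\},\qquad V_0=\{\psi=0\text{ on }K\},\qquad V_\infty=\{\psi=0\text{ on }\R\times[\theta/2,\theta]\}.
$$
The constant $\psi|_K$ is the flux through the gap. Put
$$
b(\psi_1,\psi_2,\psi_3)=\int_S(\nabla^\perp\psi_1\cdot\nabla)\nabla^\perp\psi_2\cdot\nabla^\perp\psi_3 .
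$$
The part of this integral over $S_j$ is bounded by the product of the three $H^2(S_j)$ norms, up to a constant. We look for $u=\nabla^\perp\Psi$, with $\Psi\in\Psi_0+H$ constant on $K$, such that
\begin{equation}\label{weak}
\int_S\left(\partial_t\nabla\Psi\cdot\nabla\xi+\nu\Delta\Psi\Delta\xi\right)+b(\Psi,\Psi,\xi)=0
\end{equation}
for all $\xi\in V$ with bounded support. Every solenoidal field in $C_c^\infty(\Omega)$ is of the form $\nabla^\perp\xi$ with such a $\xi$. Hence \eqref{weak} yields \eqref{NS} with a single--valued pressure. The linearization at a function $\Psi(x,y)$ is the bilinear form
$$
a(\psi,\xi)=\int_S\left(\lambda\nabla\psi\cdot\nabla\xi+\nu\Delta\psi\Delta\xi\right)+b(\Psi,\psi,\xi)+b(\psi,\Psi,\xi).
$$

The next lemma says that a plate of any length is a small perturbation if it lies close to the wall. The proof is the duality argument of Schatz \cite{Schatz} for Galerkin methods.

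\begin{lem}\label{layer}
Let $p_0=(\lambda_0,\nu_0)$ with $\nu_0>0$, and let $J$ be a compact interval which contains the real part of no root of $p_0$. If $\theta+|p-p_0|+\|\Psi-\Psi_0\|_{ul}$ is small, then for $\gamma\in J$ and $\mathcal V=V_0$ or $V_\infty$ the map $\psi\mapsto a(\psi,\cdot)$ is an isomorphism from $\mathcal V^\gamma$ to $(\mathcal V^{-\gamma})'$. The inverses are uniformly bounded and agree on the intersections of their domains. If $0\in J$, this map is also an isomorphism from $V$ to $V'$, with uniformly bounded inverse.
\end{lem}

\begin{proof}
Changing $p$ and $\Psi$ changes the form little in norm, so we may take $p=p_0$ and $\Psi=\Psi_0$. Put $a_\gamma(\psi,\xi)=a(e^{\gamma x}\psi,e^{-\gamma x}\xi)$, let $\mathcal V$ be any of the three spaces, and suppose that $\psi\in\mathcal V$ satisfies $a_\gamma(\psi,\cdot)=f$ on $\mathcal V$. By the transposed form of \eqref{Fourier}, there is $z\in H$ with
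$$
a_\gamma(\xi,z)=(\xi,\psi)_{H^1}\quad\text{for all }\xi\in H,\qquad \|z\|_{H^3}\leq C\|\psi\|_{H^1}.
$$
Let $z_\theta$ be the product of $z$ with a fixed cut--off function of $y/\theta$, equal to $0$ for $y\leq\theta$ and to $1$ for $y\geq2\theta$. Then $z_\theta\in\mathcal V$, and the Poincar\'e and trace inequalities give
$$
\|z-z_\theta\|\leq C\|D^2z\|_{L^2(y<2\theta)}\leq C\theta^{1/2}\|z\|_{H^3}.
$$
Therefore
$$
\|\psi\|_{H^1}^2=\langle f,z_\theta\rangle+a_\gamma(\psi,z-z_\theta)\leq C\left(\|f\|_{\mathcal V'}+\theta^{1/2}\|\psi\|\right)\|\psi\|_{H^1}.
$$
Together with G\aa rding's inequality
\begin{equation}\label{Garding}
\|\psi\|^2\leq C\Re a_\gamma(\psi,\overline\psi)+C\|\psi\|^2_{H^1},
\end{equation}
this yields $\|\psi\|\leq C\|f\|_{\mathcal V'}$ for small $\theta$. The transposed form obeys the same estimate, so the operator $T_\gamma$ defined by $a_\gamma$ is invertible. Finally, if $f$ has bounded support, $e^{\gamma x}T_\gamma^{-1}e^{-\gamma x}f$ is holomorphic in $\gamma$ and independent of $\Im\gamma$, hence constant. By density the inverses agree.
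\end{proof}

Note that exponential weights do not preserve $V$. This is how the feedback enters the problem.

For the rest of the section we fix an admissible point $p_0=(-i\omega_0,\nu_0)$. We choose $\eta>0$ so that, in the strip $|\Re\mu|\leq8\eta$, the point $(0,\nu_0)$ has no roots and $p_0$ has only imaginary roots. The parameter $p$ ranges over a small complex ball $\cD$ centred at $p_0$. A function $\psi\in V_0$, or a functional $f$ on $V_0$, is said to be \emph{localized at} $x_0$ if its product with $\cosh(8\eta(x-x_0))$ is bounded in $V_0$, or in $V_0'$, uniformly in $\theta$, $L$ and $p$.

\subsection{The steady flow}
For $q\in\C$, let $\Pi_q\in C^1[0,2]$ be equal to $q$ on $[\theta/2,\theta]$ and cubic on $[0,\theta/2]$ and on $[\theta,2]$, with
$$
\Pi_q(0)=\Pi_q'(0)=\Pi_q'(2)=0,\qquad \Pi_q(2)=Q.
$$
It describes Poiseuille flows of fluxes $q$ and $Q-q$ below and above the plate. The two values of $\Pi_q'''$, and hence the two pressure gradients, agree when $q$ equals
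$$
q_\theta=\frac{Q(\theta/2)^3}{(\theta/2)^3+(2-\theta)^3}.
$$
Let $\varrho(x)$ be a cut--off function equal to $1$ on $[0,L]$ and supported in $(-1,L+1)$. We put $\Psi^q=\Psi_0+\varrho(\Pi_q-\Psi_0)$.

\begin{pro}\label{steady}
For small $\theta$ and complex $\nu$ near $\nu_0$, equation \eqref{weak} has a steady solution
$$
\Psi=\Psi^q+w_l+w_r,\qquad |q-q_\theta|\leq C\theta^2L^{-1/2},
$$
where $\theta^{-1/2}w_l$ and $\theta^{-1/2}w_r$ are localized at $0$ and at $L$. The quantities $q$, $w_l$, $w_r$ are holomorphic in $\nu$ and real for real $\nu$. Moreover, $\|\Psi-\Psi_0\|_{ul}+\|\Pi_q-\Psi_0\|_{H^2(0,2)}\leq C\theta^{1/2}$.
\end{pro}

\begin{proof}
Suppose that $|q-q_\theta|\leq C\theta^2$. Then $N=\Pi_q-\Psi_0$ satisfies $\|N\|_{H^2(0,2)}\leq C\theta^{1/2}$. The residual of $\Psi^q$ in \eqref{weak} is
$$
\langle r_q,\xi\rangle=\nu\int_S\left(\varrho N''\xi_{yy}+2\varrho'N'\xi_{xy}+\varrho''N\xi_{xx}\right)+b(\Psi^q,\Psi^q,\xi).
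$$
The integrand of $b$ vanishes where the flow is parallel. For $\theta<x<L-\theta$ and $\xi\in V$, the integral $\int_0^2N''\xi_{yy}\,dy$ equals $\xi|_K$ times the difference of the two values of $\Pi_q'''$. Consequently,
\begin{equation}\label{residual}
|\langle r_q,\xi\rangle|\leq C\theta^{1/2}\|\xi\|_{H^2(\{|x|<1\}\cup\{|x-L|<1\})},
\end{equation}
provided that $\xi\in V_0$, or that $\xi\in V$ and $q=q_\theta$.

By Lemma \ref{layer} on $V$ with $\lambda=0$, the contraction principle gives a solution $\Psi=\Psi^{q_\theta}+\tilde w$, with $\tilde w\in V$ holomorphic in $\nu$ and $\|\tilde w\|\leq C\theta^{1/2}$. Let $q=\Psi|_K$. Integrating $|\tilde w_{yy}|^2$ over the gap, we get
$$
|q-q_\theta|^2\theta^{-3}L\leq C\|\tilde w\|^2\leq C\theta .
$$
This is the bound on $q$, and it implies $\|\Psi^q-\Psi^{q_\theta}\|\leq C\theta^{1/2}$. So $w=\Psi-\Psi^q$ belongs to $V_0$, and $\|w\|\leq C\theta^{1/2}$. It solves $a(w,\cdot)=-r_q$ on $V_0$, where $a$ is formed with $\lambda=0$ and the function $\Psi^q+w/2$. We split $r_q$ into its parts near $0$ and near $L$, and conclude by \eqref{residual} and Lemma \ref{layer} with $J=[-8\eta,8\eta]$.
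\end{proof}

From now on $a$ is the linearization at this steady flow, and $T=T(p):V\to V'$ is the associated operator. We write $a_\infty$ for the linearization at $\Pi_q$.

\subsection{Transmission along the plate}
Lemma \ref{layer} provides an inverse $G$ of $a$ on $V_0^\eta$. It also provides inverses $G_\infty^+$ of $a_\infty$ on $V_\infty^\gamma$, for $\eta\leq\gamma\leq4\eta$, and $G_\infty^-$ on $V_\infty^{-\eta}$.

The problem on $V_\infty$ is invariant under translations and splits into two channels. The gap has no roots with $|\Re\mu|\leq8\eta$, because there the last term of \eqref{Garding} is absorbed by the Poincar\'e inequality. In the upper channel we use the variable $(y-\theta)/h$. This shows that its roots are $h^{-1}$ times the roots of
\begin{equation}\label{scaling}
\tilde p=\left(\frac{\lambda h^2}{k},\frac\nu k\right),\qquad\text{where}\quad h=1-\frac\theta2,\quad k=1-\frac qQ .
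\end{equation}
Those with $|\Re\mu|\leq8\eta$ will be called \emph{inner roots}. Their eigenfunctions are extended by zero to $y<\theta$. The roots of $p$ in the same strip will be called \emph{outer roots}. For small $\cD$ and $\theta$, all of them satisfy $|\Re\mu|<\eta/2$. As $L\to\infty$, $k$ tends to $k_\theta=1-q_\theta/Q=1-O(\theta^3)$, uniformly in $\cD$.

By a \emph{thin limit} we mean a sequence along which $\theta\to0$, $L\to\infty$ and $p\to p_0$.

\begin{pro}\label{transmission}
Let $f$ and $f^*$ be functionals localized at $0$ and at $L$. There are functionals $g$ and $g^*$ on $V_\infty$, holomorphic in $p$ if $f$ and $f^*$ are, such that $\cosh(7\eta x)g$ and $\cosh(7\eta(x-L))g^*$ are uniformly bounded and the following holds.
\begin{enumerate}
\item If the inner roots $\mu_j$ are simple, with associated $\phi_j$, $\phi_j^*$, $d_j$, then
$$
\langle f^*,Gf\rangle=\sum_j\frac{\langle g,e^{-\mu_jx}\phi_j^*\rangle\,\langle g^*,e^{\mu_j(x-L)}\phi_j\rangle}{d_j}\,e^{\mu_jL}+O(e^{-\eta L/2}).
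$$
\item Suppose that, in a thin limit, $f\to f^0$ as distributions in $S$, and that $\varphi_\theta\in H^2_0(\theta,2)$ tends to $\varphi$ in $H^2(0,2)$. Then, locally uniformly in $|\Re\mu|<\eta$,
$$
\langle g,e^{-\mu x}\varphi_\theta\rangle\to\langle f^0,e^{-\mu x}\varphi\rangle-\langle\cL_\mu F(\mu),\varphi\rangle ,
$$
where $\cL_\mu$ is taken at $p_0$, and $F$ is holomorphic with values in $H^2_0(0,2)$. The same holds for $g^*$ and $f^*$ in the variable $L-x$, with $\cL_\mu^t$ in place of $\cL_\mu$.
\end{enumerate}
\end{pro}

\begin{proof}
Put $X=Gf$ and $X^*=G^tf^*$. Then $e^{-\eta x}X$ and $e^{-\eta(L-x)}X^*$ are bounded in $H$.

\medskip\noindent
{\it $\bullet$ First step: Comparison with the infinite plate.}
Let $\zeta_l(x)$ be equal to $0$ for $x\leq1$ and to $1$ for $x\geq2$, and let $\zeta(x)=\zeta_l(x)\zeta_l(L-x)$. Then $\zeta X\in V_\infty$. For $\xi\in V_\infty$ we have, with $w=w_l+w_r$,
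$$
a_\infty(\zeta X,\xi)=\langle f,\zeta\xi\rangle+\big\{a_\infty(\zeta X,\xi)-a_\infty(X,\zeta\xi)\big\}-b(w,X,\zeta\xi)-b(X,w,\zeta\xi).
$$
The term in braces is supported where $\zeta'\neq0$. Let $g$ be the sum of the term with $f$, the part of the braces over $1\leq x\leq2$, and the terms with $w_l$. Let $\tilde g$ be the rest. Both are supported in $1\leq x\leq L-1$. By Proposition \ref{steady},
$$
\|e^{7\eta x}g\|_{V_\infty'}\leq C,\qquad \|e^{-4\eta x}\tilde g\|_{V_\infty'}\leq Ce^{-3\eta L}.
$$
Let $Y=G_\infty^+g$ and $\Sigma=S\cap\{|x-L/2|<1\}$. Since $\zeta X=Y+G_\infty^+\tilde g$, we obtain
\begin{equation}\label{middle}
\|X-Y\|_{H^2(\Sigma)}\leq Ce^{2\eta L}e^{-3\eta L}=Ce^{-\eta L}.
\end{equation}
Exchanging the two ends and transposing, we define $g^*$ and $Y^*=(G_\infty^+)^tg^*$. Then $X^*-Y^*$ also satisfies \eqref{middle}.

\medskip\noindent
{\it $\bullet$ Second step: Proof of (1).}
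Let $\vartheta(x)$ pass from $0$ to $1$ inside $\Sigma$. The form $[\psi,\xi]=a(\vartheta\psi,\xi)-a(\psi,\vartheta\xi)$ is bounded on $H^2(\Sigma)\times H^2(\Sigma)$. It differs by $O(e^{-4\eta L})$ from the form $[\cdot,\cdot]_\infty$ built with $a_\infty$. By the equations and the localization of the data,
$$
[X,X^*]=\langle f^*,\vartheta X\rangle-\langle f,\vartheta X^*\rangle=\langle f^*,X\rangle+O(e^{-3\eta L}),
$$
and likewise $[Y,Y^*]_\infty=\langle g^*,Y\rangle+O(e^{-3\eta L})$. The four functions are $O(e^{\eta L/2})$ in $H^2(\Sigma)$. Hence \eqref{middle} gives
$$
\langle f^*,Gf\rangle=\langle g^*,G_\infty^+g\rangle+O(e^{-\eta L/2}).
$$
We now move the line of integration in \eqref{Fourier} from $\eta$ to $-\eta$. The residues give the sum in (1), and $\langle g^*,G_\infty^-g\rangle=O(e^{-\eta L})$.

\medskip\noindent
{\it $\bullet$ Third step: Proof of (2).}
Each $\xi\in C_c^\infty(S)$ belongs to $V_\infty$ for small $\theta$. Thus every weak limit point of $X$ in $H^\eta$ solves $T_SX^0=f^0$, and this determines it. From the definition of $g$ we get, as distributions,
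$$
g\to T_S(\zeta_lX^0)=f^0-T_S\big((1-\zeta_l)X^0\big).
$$
The transform $F$ of $(1-\zeta_l)X^0$ is holomorphic for $\Re\mu<\eta$. The uniform bound on $g$ allows us to approximate $e^{-\mu x}\varphi$ by functions in $C_c^\infty(S)$, and (2) follows.
\end{proof}

\subsection{The flux through the gap}
We next construct an element $\chi\in V$ with $\chi|_K=1$ which solves the linearized equation up to localized errors. Let $W\in H^2_0(0,2)$ be equal to $1$ on $[\theta/2,\theta]$ and solve $\nu W''''=\lambda W''$ on the two remaining intervals. Put
\begin{equation}\label{impedance}
\mathcal I(p)=\int_0^2\left(\lambda W'^2+\nu W''^2\right)dy=\int_0^2\left(\lambda|W'|^2+\nu|W''|^2\right)dy .
\end{equation}
The second equality follows by testing the equation with $W-\overline W$. In particular, $\mathcal I\neq0$ at real points. In the gap, $W$ differs by $O(\theta^{1/2})$ in $H^2$ from the cubic with the same boundary values, as an energy estimate shows. On $(\theta,2)$ it is bounded with its derivatives. In a thin limit it tends to the solution $W_0$ on $(0,2)$ with $W_0(0)=1$ and $W_0'(0)=W_0(2)=W_0'(2)=0$.

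Near the ends we use the Stokes flow $Z$ of Lemma \ref{nose}, and we set $Z_\theta(x,y)=Z(x/\theta,y/\theta)$. That lemma also provides a limit $Z_0$ and a real number $\beta$, which depends only on $P$. Let $\rho$ be a radial cut--off function, equal to $1$ in the disc of radius $1/2$ and supported in the unit disc. Let $\sigma(x)$ be equal to $0$ for $x\leq-1/4$ and to $1$ for $x\geq1/4$. We define
\begin{equation}\label{chi}
\chi=\rho Z_\theta+(1-\rho)\sigma W\quad\text{for }x\leq L/2,\qquad \chi(L-x,y)=\chi(x,y).
\end{equation}

\begin{pro}\label{coupling}
The functionals $f=a(\chi,\cdot)$ and $f^*=a(\cdot,\chi)$ on $V_0$ can be written as $f=f_l+f_r$ and $f^*=f_l^*+f_r^*$, with holomorphic terms localized at $0$ and at $L$, respectively. In a thin limit, $f_l$ and $f_r^*(L-\cdot)$ converge to distributions $f^0$ and $f^{*0}$. For an imaginary root $\mu$ of $p_0$,
\begin{equation}\label{coupl}
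\langle f^0,e^{-\mu x}\phi^*\rangle=\frac{\nu_0}\mu\left(\phi^{*\prime\prime\prime}-\beta\mu\phi^{*\prime\prime}\right)(0),\qquad
\langle f^{*0},e^{-\mu x}\phi\rangle=\frac{\nu_0}\mu\left(\phi'''-\beta\mu\phi''\right)(0).
\end{equation}
\end{pro}

\begin{proof}
{\it $\bullet$ First step: Uniform bounds.}
The local $H^2$ norms of $\chi$ blow up as $\theta\to0$, but Lemma \ref{nose} gives $y|\nabla\chi|\leq C$. Let $\Phi$ be $\Psi$, $w_l$ or $w_r$. We have $b(\Phi,\chi,\xi)=-b(\Phi,\xi,\chi)$. So, by Hardy's inequality in $y$, each convective term involving $\Phi$, $\chi$ and $\xi$ is bounded by
\begin{equation}\label{Hardy}
C\int_S\left(\frac{|\nabla\Phi|}y|D^2\xi|+|D^2\Phi|\frac{|\nabla\xi|}y\right)\leq C\sum_j\|\Phi\|_{H^2(S_j)}\|\xi\|_{H^2(S_j)}.
\end{equation}

If $\xi\in V_0$ is supported in $1<x<L-1$, then $\chi=W$ on its support and $a_\infty(W,\xi)=a_\infty(\xi,W)=0$. Only the terms with $w_l$ and $w_r$ remain, and \eqref{Hardy} shows that they are localized.

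Now let $\xi\in V_0$ be supported in $|x|<3$. By Hardy's inequality again, $|\int\nabla\chi\cdot\nabla\xi|\leq C\|\xi\|$. Since $Z_\theta$ is biharmonic outside $\theta P$,
\begin{equation}\label{viscous}
\int_S\Delta\chi\Delta\xi=\int_S\Delta\big[(1-\rho)(\sigma W-Z_\theta)\big]\Delta\xi .
\end{equation}
The function in brackets is bounded in $H^2(S\cap\{|x|<3\})$. Indeed, outside the gap both of its terms are, and in the gap $W$ and $Z_\theta$ are close to the same cubic. The right end is symmetric, and $\chi=0$ outside $-1<x<L+1$. A partition of unity gives the decompositions.

\medskip\noindent
{\it $\bullet$ Second step: The limit.}
In a thin limit, $\chi$ tends to $\chi^0=\rho Z_0+(1-\rho)\sigma W_0$ in $C^\infty_{loc}(S)$. Hence $f^0=T_S\chi^0$, which is supported in $|x|\leq1$. Let $\chi^\delta$ be obtained from $\chi^0$ by replacing $Z_0(x,y)$ with $Z_0(x,y+\delta)$. It is smooth in $\overline S$, and $T_S\chi^\delta$ is supported in $|x|\leq1$ too. The estimates of the first step, including \eqref{viscous}, hold for $\chi^\delta$ and all $\xi\in H$, uniformly in $\delta$. Therefore $T_S\chi^\delta\rightharpoonup f^0$ in $H^{-2}(S)$ as $\delta\to0$.

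The function $\partial_x\chi^\delta$ has bounded support. Its transform $v(y)=\int e^{-\mu x}\partial_x\chi^\delta dx$ satisfies $v(2)=v'(2)=0$. By Green's formula,
$$
\mu\langle T_S\chi^\delta,e^{-\mu x}\phi^*\rangle=\int_0^2(\cL_\mu v)\phi^*dy=\nu_0\left(v\phi^{*\prime\prime\prime}-v'\phi^{*\prime\prime}\right)(0).
$$
By \eqref{Z0}, $\chi^\delta(\cdot,0)$ tends to the Heaviside function, and $\partial_y\chi^\delta(\cdot,0)$ tends to $\beta$ times the Dirac mass. So $v(0)\to1$ and $v'(0)\to\beta\mu$, which proves the first formula. In the variable $L-x$ the transpose of $T_S$ has symbol $\cL_\mu^t$, and the same computation proves the second one.
\end{proof}

With $\theta$ fixed, we have $a(\chi,\chi)=L\mathcal I+O(1)$ as $L\to\infty$. The boundedness of $G$ on $V_0^\eta$ shows that $\langle f_l^*,Gf_l\rangle$, $\langle f_r^*,Gf_r\rangle$ and $\langle f_l^*,Gf_r\rangle$ are $O(1)$. Thus the holomorphic function
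$$
E(p):=a(\chi,\chi)-\langle f^*,Gf\rangle
$$
satisfies
\begin{equation}\label{E}
E(p)=L\,\mathcal I(p)-\langle f_r^*,Gf_l\rangle+O_\theta(1),\qquad p\in\cD .
\end{equation}

\section{Bifurcation of periodic solutions}\label{SecHopf}

\subsection{A bifurcation criterion}
We keep the setting of Section \ref{SecPlate}. A real point $p_1\in\cD$ is called a \emph{Hopf point} if $T(p_1)$ is a Fredholm operator, the kernels of $T(p_1)$ and $T(p_1)^t$ have dimension one, with generators $\psi$ and $\psi^*$, and the map
\begin{equation}\label{transv}
\R^2\ni(\omega,\nu)\mapsto\langle T(-i\omega,\nu)\psi,\psi^*\rangle\in\C
\end{equation}
has invertible derivative at $p_1$. This means that a simple eigenvalue crosses the imaginary axis with nonzero speed. The following argument is the usual one, compare \cite{CR,Galdi}.

\begin{pro}\label{Hopf}
If $\cD$ and $\theta$ are small, then a family of solutions with properties (1)--(3) of Theorem \ref{main} bifurcates from every Hopf point.
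\end{pro}

\begin{proof}
Let $p_1=(-i\omega_1,\nu_1)$. By Ladyzhenskaya's inequality, the convective terms of $a(\xi,\overline\xi)$ are bounded by $C\|\xi\|^{3/2}\|\nabla\xi\|_{L^2}^{1/2}$. Hence, for $\lambda=-in\omega_1$ and $n\geq n_0$,
$$
\Re a(\xi,\overline\xi)-\Im a(\xi,\overline\xi)\geq c\|\xi\|^2,\qquad \xi\in V,
$$
with $n_0$ independent of $\theta$ and $L$. For $n=0$ and $2\leq n<n_0$ we apply Lemma \ref{layer} on $V$, using that $p_0$ is admissible. Thus the operators $T(-in\omega_1,\nu_1)$, $n\neq\pm1$, have uniformly bounded inverses.

Let $\mathcal X$ be the space of real functions $v=\sum_nv_ne^{-in\tau}$, with $v_n\in V$ and
$$
\sum_n\left(\|v_n\|^2+n^2\|\Delta v_n\|_{V'}^2\right)<\infty,
$$
and let $\mathcal Y$ be the space of real elements of $L^2(\R/2\pi\mathbb Z;V')$. For $v\in\mathcal X$, the gradient $\nabla v$ lies in $L^\infty_\tau L^2\cap L^2_\tau H^1\subset L^4_\tau L^4$. So $v\mapsto b(v,v,\cdot)$ is a bounded quadratic map from $\mathcal X$ to $\mathcal Y$. The function $\Psi+\varepsilon v(\omega t)$ solves \eqref{weak} if
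\begin{equation}\label{periodic}
-\omega\partial_\tau\Delta v+T(0,\nu)v+\varepsilon b(v,v,\cdot)=0 .
\end{equation}
We add the condition that $v_1-\psi$ be orthogonal to $\psi$ in $V$. For $\varepsilon=0$ there is the solution $v=2\Re(\psi e^{-i\tau})$, $(\omega,\nu)=(\omega_1,\nu_1)$.

The derivative of \eqref{periodic} with respect to $(v,\omega,\nu)$ acts mode by mode. For $n\neq\pm1$ it is invertible by the first paragraph, and the equation controls $n\|\Delta v_n\|_{V'}$. For $n=1$ it is
$$
(\dot v_1,\dot\omega,\dot\nu)\mapsto T(p_1)\dot v_1+(\dot\omega\,\partial_\omega T+\dot\nu\,\partial_\nu T)\psi,\qquad \dot v_1\perp\psi,
$$
which is invertible by the definition of a Hopf point. The Implicit Function Theorem gives an analytic curve of solutions. Since $v_1\neq0$, the minimal period is $2\pi/\omega$ when $\varepsilon\neq0$. Smoothness, the $H^1$ bound and the uniform convergence as $|x|\to\infty$ follow from the regularity theory of two--dimensional solutions in the energy class, see \cite{Temam}.
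\end{proof}

We also need to compare the weighted and the unweighted problems. Here $\theta$ and $L$ are fixed.

\begin{lem}\label{ends}
Let $p\in\cD$ have no imaginary outer root, and let its outer roots with positive real part be simple. Denote by $\mathcal N$ the span of their modes $e^{\mu x}\phi$. Then $T$ is a Fredholm operator, and:
\begin{enumerate}
\item if $\psi\in H^\eta$ solves the linearized equation for $x>L+1$, then $\psi\in H+\mathcal N$ for $x>L+2$;
\item if $\psi\in H$ solves it for $x<-1$, then $\psi\in H^\eta+\mathcal N$ for $x<-2$.
\end{enumerate}
The corresponding bounds are locally uniform in $p$. The same holds for the transposed equation in the variable $L-x$.
\end{lem}

\begin{proof}
Cut $\psi$ off to the half--strip in question. By Proposition \ref{steady}, the image of the resulting function under $T_S$ decays like $e^{-7\eta|x|}$ in $H^{-2}$. Moving the line of integration in \eqref{Fourier} between $0$ and $\eta$ gives (1) and (2). Next, far from the plate $T$ is a small perturbation of $T_S$, which is invertible on $H$. With a partition of unity and \eqref{Garding}, we get $\|\psi\|\leq C\|T\psi\|_{V'}+C\|\psi\|_{H^1(S')}$ for a bounded set $S'$. The same is true for $T^t$, so $T$ is Fredholm.
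\end{proof}

\subsection{One neutral wave}
The next result makes no use of Theorem \ref{WB}.

\begin{theo}\label{one}
Let $U=\pm y(2-y)$, and let $p_0$ be an admissible point with exactly one imaginary root $\mu_0$. Suppose that:
\begin{enumerate}
\item[(H1)] $\mu_0$ is simple, its continuation $(\omega,\nu)\mapsto\mu$ is a local diffeomorphism, and $\partial_\omega\Re\mu<0$;
\item[(H2)] $\phi^{*\prime\prime\prime}(0)\neq\beta\mu_0\phi^{*\prime\prime}(0)$.
\end{enumerate}
Then any given neighbourhood of $p_0$ contains a Hopf point, if $\theta$ is small and $L\geq L_0(\theta)$.
\end{theo}

\begin{proof}
{\it $\bullet$ First step: Reduction to $E$.}
Suppose that the outer root of $p$ has negative real part, so that $\mathcal N=\{0\}$. By Lemma \ref{ends}, $\psi(p)=\chi-Gf$ belongs to $V$. It is locally bounded in $V$, hence holomorphic with values in $V$. By construction,
\begin{equation}\label{TE}
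\langle T(p)\psi(p),\xi\rangle=E(p)\,\xi|_K,\qquad \xi\in V .
\end{equation}
Conversely, let an element of $\ker T$ have the value $c$ on $K$. By Lemma \ref{ends} it lies in $c\chi+V_0^\eta$, so it equals $c\psi(p)$. The same reasoning applies to $T^t$, with $\psi^*=\chi-G^tf^*$ and the same function $E$. Hence, at a zero of $E$, both kernels have dimension one. Differentiating \eqref{TE} there with $\xi=\psi^*$, we find that the derivative of \eqref{transv} is that of $E$. It therefore suffices to find a real nondegenerate zero of $E$ at which the outer root has negative real part.

\medskip\noindent
{\it $\bullet$ Second step: The coupling does not vanish.}
Let $\mu_1(p)=h^{-1}\mu(\tilde p)$ be the inner root. By \eqref{E} and Proposition \ref{transmission}(1),
$$
E(p)=L\,\mathcal I(p)-c(p)e^{\mu_1(p)L}+O_\theta(1),
$$
with $c$ holomorphic and uniformly bounded. We apply Proposition \ref{transmission}(2), whose last term vanishes at a root, and then \eqref{coupl}. In every thin limit,
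$$
c(p)\to\frac{\nu_0^2}{\mu_0^2\,d}\left(\phi^{*\prime\prime\prime}-\beta\mu_0\phi^{*\prime\prime}\right)(0)\,\left(\phi'''-\beta\mu_0\phi''\right)(0).
$$
This number is not zero, by (H2) and Lemma \ref{wall}. Thus $|c|\geq c_0>0$ on $\cD$, if $\cD$ and $\theta$ are small and $L$ is large.

\medskip\noindent
{\it $\bullet$ Third step: Zeros of $E$.}
Let $p_\theta=(-i\omega_0k_\theta h^{-2},k_\theta\nu_0)$. Its frequency is $\omega_0(1+\theta+O(\theta^2))$ and its viscosity is $\nu_0+O(\theta^3)$. Its outer root therefore satisfies
$$
\Re\mu(p_\theta)=\theta\,\omega_0\,\partial_\omega\Re\mu(p_0)+O(\theta^2)<0 .
$$
Fix such a $\theta$ and let $L\to\infty$. By \eqref{scaling}, $\mu_1$ converges with its derivatives to a function which takes the imaginary value $\mu_0/h$ at $p_\theta$. By (H1), the derivative $\ell$ of this function at $p_\theta$ maps the plane $i\R\times\R$ isomorphically onto $\C$. So there are real points $p_L\to p_\theta$ with
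$$
\mu_1(p_L)=\frac{\mu_0}h+\frac{\log L}L .
$$
Every sequence of lengths tending to infinity has a subsequence along which $c(p_L)e^{\mu_0L/h}$ tends to some $c_\infty\neq0$. Along it,
$$
\frac1LE\Big(p_L+\frac zL\Big)\to\mathcal I(p_\theta)-c_\infty e^{\ell(z)},
$$
locally uniformly in $z\in\C^2$, and so with derivatives. Since $\mathcal I(p_\theta)\neq0$, the limit has nondegenerate zeros in $i\R\times\R$. They persist, and they give Hopf points which tend to $p_\theta$. As the original sequence was arbitrary, such Hopf points exist for all large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $\omega(s)\neq\omega(-s)$]
Let $\phi^*$ correspond to $s=0$. By Lemma \ref{wall}, there is a sign $\epsilon\in\{1,-1\}$ such that
$$
\phi^{*\prime\prime\prime}(0)\neq\epsilon\,i\beta\alpha(0)\phi^{*\prime\prime}(0).
$$
The eigenvalue $\Lambda$ is simple, so this remains true for $|s|\leq s_0$ after reducing $s_0$. Put $R^*=1/\nu(s_0)$. Choose $s$ of sign $\epsilon$ with $1/\nu(s)\in I$, and let $p_0=(-i\omega(s),\nu(s))$. By Proposition \ref{neutral}, $p_0$ is admissible and $i\alpha(s)$ is its only imaginary root. If $\epsilon=1$, then (H1) and (H2) hold. If $\epsilon=-1$, they hold after the reflection $x\mapsto L-x$, which changes $\mu$ into $-\mu$. We conclude by Theorem \ref{one} and Proposition \ref{Hopf}.
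\end{proof}

\subsection{Two neutral waves with the same frequency}
In the remaining alternative the second wave closes the loop. We show that each end of the plate reflects one wave into the other.

\begin{proof}[Proof of Theorem \ref{main} when $\omega$ is even]
We take $U=y(2-y)$ and $p_0=(-i\omega(0),\nu_*)$. This point is admissible, and its only imaginary root is $\mu_*=i\alpha(0)$. The function $\Lambda(\cdot,\nu(s))$ takes the same value at the two points $\alpha(\pm s)$, so $\partial_\alpha\Lambda=0$ at $s=0$. By Theorem \ref{WB}(4), the zero of $\Lambda(\cdot,\nu_*)+i\omega(0)$ at $\alpha(0)$ is exactly double. Hence there are two inner and two outer roots, counted with multiplicity. Fix a small $s_1\in(0,s_0)$, put $R^*=1/\nu(s_1)$, and consider the arc
$$
p(s)=\left(-i\omega(s)k_\theta h^{-2},\,k_\theta\nu(s)\right)\in\cD,\qquad |s|\leq s_1 .
$$
Note that $p(s)=p(-s)$, and that the inner roots of $p(s)$ tend to $i\alpha(\pm s)/h$ as $L\to\infty$.

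Since $\omega$ is even, it is an analytic function of the viscosity. So at the viscosity $k_\theta\nu(s)<\nu_*$ the only neutral frequency is $\omega(s)+O(\theta^3)$. For small $\theta$ the frequency of $p(s)$ is larger. By Proposition \ref{neutral}, when the frequency increases from the neutral value the two roots move to opposite sides of the imaginary axis, and they do not return to it. Thus, in a complex neighbourhood of the arc independent of $L$, one outer root has negative real part and the other one, $\mu_o$, has positive real part. The latter is simple, with associated $\phi_o$, $\phi_o^*$, $d_o$.

\medskip\noindent
{\it $\bullet$ First step: Reduction to a matrix.}
Let $\zeta_-$ be equal to $1$ for $x\leq-3$ and to $0$ for $x\geq-2$, and let $\zeta_+(x)=\zeta_-(L-x)$. Put $\chi_1=\chi_1^*=\chi$ and
$$
\chi_2=\zeta_-e^{\mu_ox}\phi_o,\qquad \chi_2^*=\zeta_+e^{-\mu_o(x-L)}\phi_o^*,\qquad \chi_3=\zeta_+e^{\mu_o(x-L)}\phi_o .
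$$
Let $f_j=a(\chi_j,\cdot)$ and $f_j^*=a(\cdot,\chi_j^*)$. Then $f_2$ is localized at $0$, $f_2^*$ is localized at $L$, and $f_3$ decays like $e^{-7\eta(x-L)}$. For $i,j\in\{1,2\}$ we define
$$
\psi_j=\chi_j-Gf_j,\qquad \psi_i^*=\chi_i^*-G^tf_i^*,\qquad M_{ij}=a(\chi_j,\chi_i^*)-\langle f_i^*,Gf_j\rangle .
$$
We have $M_{11}=E$, $M_{1j}=a(\psi_j,\chi)$ and $M_{2j}=\langle f_2^*,\psi_j\rangle$. By Lemma \ref{ends}, there are numbers $b_j$ such that $\psi_j-b_j\chi_3\in V$.

Apply Green's formula to the pairs $(\psi_j,\chi_2^*)$ and $(\chi_3,\psi_i^*)$. At $x=+\infty$ only the product of the modes $e^{\mu_ox}\phi_o$ and $e^{-\mu_ox}\phi_o^*$ leaves a boundary term, and that term is $d_o$. We get $M_{2j}=-d_ob_j$ and $\langle f_3,\psi_i^*\rangle=d_o\delta_{i2}$. Hence
\begin{equation}\label{TM}
\langle T(\psi_j-b_j\chi_3),\xi\rangle=M_{1j}\,\xi|_K+M_{2j}\,d_o^{-1}\langle f_3,\xi\rangle,\qquad \xi\in V .
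\end{equation}
By Lemma \ref{ends}(2), every element of $\ker T$ is a combination $\sum c_j\psi_j$. Such a combination lies in $\ker T$ exactly when $Mc=0$. In the same way, $\ker T^t$ consists of the functions $\sum c_i^*\psi_i^*$ with $M^tc^*=0$.

Suppose that $M_{11}\neq0$, and put $\widetilde E=M_{22}-M_{21}M_{12}/M_{11}$. At a zero of $\widetilde E$ both kernels have dimension one, with $c=(-M_{12}/M_{11},1)$ and $c^*=(-M_{21}/M_{11},1)$. Differentiating \eqref{TM} shows that the derivative of \eqref{transv} is $c^*\cdot(dM)c=d\widetilde E$. So real nondegenerate zeros of $\widetilde E$ are Hopf points.

\medskip\noindent
{\it $\bullet$ Second step: Both waves are excited.}
For $\mu$ near $\mu_*$, let $\phi_\mu$ and $\phi_\mu^*$ be holomorphic families of eigenfunctions of the upper channel and of its transpose. They are obtained by rescaling those of the simple eigenvalue $\Lambda(-ih\mu,\nu/k)$. At an inner root they are the functions $\phi_j$ and $\phi_j^*$. Let $g$ and $g^*$ be associated with $f_2$ and $f_2^*$ by Proposition \ref{transmission}, and put
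$$
A(\mu,p)=\langle g,e^{-\mu x}\phi_\mu^*\rangle,\qquad A^*(\mu,p)=\langle g^*,e^{\mu(x-L)}\phi_\mu\rangle .
$$
These functions are holomorphic and uniformly bounded.

Consider a thin limit with $p=p(0)$, and use the same letters for the limits of the eigenfunctions. With a fixed normalization of $\phi_o$, we have $f_2\to T_S(\zeta_-e^{\mu_*x}\phi_{\mu_*})$. The transform of $\zeta_-e^{\mu_*x}$ continues to a meromorphic function whose only singular part is $1/(\mu_*-\mu)$. By Proposition \ref{transmission}(2), there is a holomorphic $F_1$ such that
\begin{align*}
A(\mu,p(0))&\to\Big\langle\cL_\mu\Big(\frac{\phi_{\mu_*}}{\mu_*-\mu}+F_1(\mu)\Big),\phi_\mu^*\Big\rangle\\
&=\big(\Lambda(-i\mu,\nu_*)+i\omega(0)\big)\Big\langle(\partial_y^2+\mu^2)\Big(\frac{\phi_{\mu_*}}{\mu_*-\mu}+F_1(\mu)\Big),\phi_\mu^*\Big\rangle .
\end{align*}
The first factor has a double zero at $\mu_*$. The second has a simple pole, since algebraic simplicity means that $\langle(\partial_y^2+\mu_*^2)\phi_{\mu_*},\phi_{\mu_*}^*\rangle\neq0$. So the limit has a simple zero. Therefore, for small $\theta$ and large $L$,
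\begin{equation}\label{dA}
|\partial_\mu A(\mu_*/h,p(0))|\geq c_0>0,
\end{equation}
and the same holds for $A^*$.

Now fix $\theta$. From any sequence $L\to\infty$ extract a subsequence along which $A$ and $A^*$ converge locally uniformly, to $A_\infty$ and $A_\infty^*$. Suppose that the analytic function $s\mapsto A_\infty(i\alpha(s)/h,p(s))$ were identically zero. As $p$ is even, $A_\infty(\cdot,p(s))$ would vanish at the two distinct points $i\alpha(\pm s)/h$. Letting $s\to0$ would contradict \eqref{dA}. The same applies to $A_\infty^*$. Hence we can choose $s\in(0,s_1)$ with $1/(k_\theta\nu(s))\in I$ such that the four numbers
$$
A_\infty(i\alpha(\pm s)/h,p(s)),\qquad A_\infty^*(i\alpha(\pm s)/h,p(s))
$$
are different from zero.

\medskip\noindent
{\it $\bullet$ Third step: Zeros of $\widetilde E$.}
Near $p(s)$ the inner roots $\mu_\pm$ are simple. Since $k$ is real for real $\nu$, formula \eqref{scaling} provides real points $p_L\to p(s)$ at which both are imaginary. For $p=p_L+z/L$ with $z$ bounded, the factors $e^{\mu_\pm L}$ are bounded. Then Proposition \ref{transmission} and \eqref{E} give $M_{11}=L\mathcal I+O(1)$, $M_{12}=O(1)$ and $M_{21}=O(1)$. Moreover, $M_{22}=-\langle f_2^*,Gf_2\rangle$. Along a further subsequence we obtain
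$$
\widetilde E\Big(p_L+\frac zL\Big)\to c_+e^{\ell_+(z)}+c_-e^{\ell_-(z)},\qquad c_\pm\neq0,
$$
locally uniformly in $\C^2$, where $\ell_\pm$ are the limits of the derivatives of $\mu_\pm$.

By Proposition \ref{neutral}(2), $\Re(\mu_+-\mu_-)$ has nonzero derivative in $\omega$. Along the arc, the limit of $\mu_+-\mu_-$ is $i(\alpha(s)-\alpha(-s))/h$, whose derivative is imaginary and not zero. Thus $\ell_+-\ell_-$ maps $i\R\times\R$ isomorphically onto $\C$, and the limit function has nondegenerate zeros in this plane. They persist and give Hopf points with $1/\nu\in I$. The original sequence was arbitrary, so this holds for all large $L$. Proposition \ref{Hopf} completes the proof.
\end{proof}

\appendix

\section{Stokes flow near an end of the plate}\label{App}

In the rescaled variables $(X,Y)$, let $\mathcal O=\{Y>0\}\setminus P$, let $\Gamma=(1,\infty)\times(0,\frac12)$ be the gap, and let $r=|(X,Y)|$. The cubic $c(Y)=12Y^2-16Y^3$ describes the Poiseuille flow of unit flux in $\Gamma$. The Poisson kernels of $\Delta^2$ in the upper half--plane, for the boundary value and for the derivative in $y$, are
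$$
\cP_0(x,y)=\frac{2y^3}{\pi(x^2+y^2)^2},\qquad \cP_1(x,y)=\frac{y^2}{\pi(x^2+y^2)} .
$$

\begin{lem}\label{nose}
There is a real function $Z\in H^2_{loc}(\{Y\geq0\})$, biharmonic in $\mathcal O$, with $Z=\partial_YZ=0$ on $\{Y=0\}$ and $Z=1$ on $P$, such that:
\begin{enumerate}
\item $|D^jZ|\leq C(1+r)^{-j}$ in $\mathcal O\setminus\Gamma$ for $j=0,1,2$, and $Z-c(Y)$ decays exponentially in $\Gamma$ with its derivatives;
\item for some $\beta\in\R$, the functions $Z(x/\theta,y/\theta)$ converge in $C^\infty_{loc}(\{y>0\})$, as $\theta\to0$, to
\begin{equation}\label{Z0}
Z_0(x,y)=\int_0^\infty\cP_0(x-s,y)\,ds+\beta\,\cP_1(x,y).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Take a smooth real function $Z_1$ on $\overline{\mathcal O}$ with the required boundary values. For large $r$, let it be equal to $c(Y)$ in $\Gamma$, and outside $\Gamma$ to a function of the polar angle which is $1$ near $0$ and vanishes near $\pi$. Then $D^2Z_1\in L^2(\mathcal O\setminus\Gamma)$. Moreover, $\int_0^{1/2}c''w_{YY}\,dY=0$ for $X>1$ and $w\in C_c^\infty(\mathcal O)$. So the functional $w\mapsto\int D^2Z_1:D^2w$ is bounded for the norm $\|D^2w\|_{L^2}$. The Riesz theorem gives a biharmonic function $Z=Z_1+w$, with $w$ in the completion of $C_c^\infty(\mathcal O)$. It is smooth up to $\partial\mathcal O$. Far inside $\Gamma$, the function $w$ is biharmonic with clamped sides and finite energy. It decays exponentially by \eqref{Fourier}, since $\Delta^2$ has no imaginary roots.

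Let $z\in\mathcal O\setminus\Gamma$, with $r=|z|$ large, and let $B_z$ be the component of $\mathcal O\cap B(z,r/4)$ containing $z$. It meets $\partial\mathcal O$ at most in a flat piece, on which $Z$ is constant and $\nabla Z=0$. Scaled elliptic estimates give
\begin{equation}\label{local}
|D^2Z(z)|\leq\frac Cr\|D^2Z\|_{L^2(B_z)},\qquad r|\nabla Z(z)|+r^2|D^2Z(z)|\leq C\sup_{B_z}|Z| .
\end{equation}
By the first estimate, $D^2Z=O(1/r)$ and $Z=O(r)$. The traces $g_0=Z(\cdot,1)$ and $g_1=\partial_YZ(\cdot,1)$ are smooth. They equal $1$ and $0$ for $X\geq1$, and they are $O(1/|X|)$ as $X\to-\infty$. We claim that
\begin{equation}\label{Poisson}
Z(X,1+Y)=\int_\R\big(\cP_0(X-s,Y)g_0(s)+\cP_1(X-s,Y)g_1(s)\big)\,ds,\qquad Y>0 .
\end{equation}
Indeed, the right side is $O(\log r)$. The difference of the two sides is biharmonic, is $O(r)$, and vanishes with its gradient on the boundary. The second estimate in \eqref{local}, applied to this difference on large half--discs, shows that its second derivatives vanish. So it is zero.

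It follows that $Z=O(\log r)$. By \eqref{local}, $D^2Z=O(r^{-2}\log r)$ outside $\Gamma$, and therefore $g_1\in L^1(\R)$. Since $\cP_1$ is bounded, \eqref{Poisson} now shows that $Z$ is bounded, and \eqref{local} gives (1). Finally, by homogeneity,
$$
Z\Big(\frac x\theta,\frac y\theta\Big)=\int_\R\Big(\cP_0(x-s,y-\theta)\,g_0\Big(\frac s\theta\Big)+\cP_1(x-s,y-\theta)\,\frac1\theta g_1\Big(\frac s\theta\Big)\Big)ds .
$$
This converges to \eqref{Z0} with $\beta=\int_\R g_1$.
\end{proof}

\end{document}
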